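\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bc{\mathbb C}
\def\bd{\mathbb D}
\def\bp{\mathbb P}
\def\mcb{\mathcal B}
\def\mcc{\mathcal C}
\def\mcf{\mathcal F}
\def\mcg{\mathcal G}
\def\mci{\mathcal I}
\def\mck{\mathcal K}
\def\mcl{\mathcal L}
\def\mcm{\mathcal M}
\def\mcn{\mathcal N}
\def\mcp{\mathcal P}
\def\mct{\mathcal T}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\HH{\mathrm H}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\gr}{gr}
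\DeclareMathOperator{\sing}{SS}

\begin{document}

\title[Perverse sheaves on multiple flag varieties]{Perverse sheaves on multiple flag varieties of finite type: purity, formality and cuspidal data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a complex connected reductive group act on a flag variety with finitely many orbits. Multiple flag varieties of finite type are the basic examples. We show that all equivariant extension groups between simple perverse sheaves are pure, and we deduce the formality conjecture of Soergel and Lunts for every such action. We also establish an analogue of generalized Springer theory: cuspidal sheaves are clean, every simple perverse sheaf is induced from a cuspidal one, and the equivariant derived category splits according to the tori of the cuspidal data. In particular every orbit closure has vanishing odd intersection cohomology. The proofs use no classification.
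\end{abstract}

\maketitle

\section{Introduction}

A product $H/P_1\times\cdots\times H/P_k$ of flag varieties of a reductive group $H$ is of finite type if the diagonal action of $H$ has finitely many orbits. Such products were determined by Magyar, Weyman and Zelevinsky for the general linear and symplectic groups (\cite{MWZ1}, \cite{MWZ2}), by Matsuki for the orthogonal groups (\cite{M1}, \cite{M2}), and in \cite{BDEK} for $F_4$. The corresponding problem for double flag varieties of symmetric pairs is surveyed in \cite{FN}.

When $k=2$ the orbit closures are essentially Schubert varieties, and their geometry is governed by the theory of Kazhdan and Lusztig (\cite{KL}). For $k=3$ much less is known. For one of the four orthogonal families in \cite{M1}, that paper proves finiteness without describing the orbits. Fresse and Nishiyama \cite[Section 1]{FN} expect that finiteness should lead to a Springer theory and to a description of the category of perverse sheaves. The purpose of this paper is to derive such a theory from finiteness alone.

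We work over $\bc$. Let $X$ be a flag variety, that is, a projective variety on which a connected semisimple group $G$ acts faithfully and transitively. Let $H$ be a connected reductive group acting on $X$ through a homomorphism $H\to G$. Our standing assumption is
$$\mathrm{(F)}\qquad H\mbox{ has finitely many orbits on }X.$$
A product of flag varieties is a flag variety. So (F) covers all multiple and double flag varieties of finite type, and the actions of all connected reductive spherical subgroups.

Let $D_H(X)$ be the bounded constructible equivariant derived category with complex coefficients (\cite{BL}). Its simple perverse sheaves, called \emph{simple sheaves} below, are the complexes $\IC(O,\mcl)$, where $O$ is an orbit and $\mcl$ is an irreducible equivariant local system on $O$. They underlie pure Hodge modules, which we normalize to have weight $0$. Let $\mci$ be their direct sum and put
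$$A=\Ext^*_H(\mci,\mci).$$
Our first result is the following.

\begin{theorem}\label{th:pure}
For all simple sheaves $\mcf,\mcg$ and all $n$, the mixed Hodge structure $\Ext^n_H(\mcf,\mcg)$ is pure of weight $n$.
\end{theorem}

Soergel and Lunts conjectured that, for a reductive group acting with finitely many orbits on a projective variety, the graded algebra $A$ determines the equivariant derived category (\cite{Lun}, \cite{So}; see also \cite{Sch}). Theorem \ref{th:pure} gives this for every such action on a flag variety.

\begin{theorem}\label{th:formal}
The dg algebra $\RHom_H(\mci,\mci)$ is formal. Hence $D_H(X)$ is equivalent to the category of perfect dg modules over $A$, where $A$ has zero differential.
\end{theorem}

\begin{remark}
(i) The conjecture was proved for toric varieties in \cite{Lun} and for smooth complete symmetric varieties in \cite{Gu}. Schn\"urer \cite{Sch} proved it for the Bruhat decomposition, which belongs to the case $k=2$. Parabolic and symmetric subgroups acting on flag varieties are treated in \cite{SVW}. For the stalks of the simple sheaves in the symmetric and spherical cases, see \cite{LV} and \cite{MS}. We know of no earlier result under (F) alone.

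(ii) The usual route to purity is to contract a transversal slice by a one-parameter subgroup of the stabilizer. This is impossible already for the variety $\mct_{(2),(2),(1,1)}$ of \cite{M1}, with $H={\rm SO}_5\cong{\rm PSp}_4$. Its points are three lines $\ell_1,\ell_2,\ell_3$ in the symplectic space $\bc^4$ together with a Lagrangian plane $\Pi\supset\ell_3$. Three general lines span a hyperplane, whose radical is a line $\ell$, and their stabilizer is the group of transvections along $\ell$. This group fixes exactly one $\Pi$, namely $\ell_3+\ell$. We get an orbit of codimension one whose stabilizer contains no nontrivial torus.

(iii) Both theorems pass to closed $H$-stable subvarieties of $X$, by keeping some of the summands of $\mci$. They also hold for a parabolic subgroup $Q$ of $H$ with finitely many orbits on $X$, because $D_Q(X)\cong D_H(H/Q\times X)$.
\end{remark}

Next we describe the simple sheaves. Let $\lambda:\bc^\times\to H$ be a cocharacter, with centralizer $L$ and attracting parabolic subgroup $P$ in $H$. Each component $F$ of the fixed point set $X^\lambda$ is a flag variety with finitely many $L$-orbits (Lemma \ref{lem:fixed}). Let $C$ be the set of points whose limit under $\lambda(t)$, $t\to0$, lies in $F$, and write
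$$F\stackrel{r}{\longleftarrow}C\stackrel{j}{\longrightarrow}X$$
for the limit map and the inclusion. The \emph{hyperbolic restriction} $\Res_\lambda:D_H(X)\to D_L(X^\lambda)$ is given on $F$ by $r_*j^!$.

For a simple sheaf $\mcc$ of $(L,F)$, let $\widetilde\mcc$ be the intermediate extension to $X$ of $r^*\mcc[\dim C-\dim F]$. It is $P$-equivariant, so it defines an $H$-equivariant complex on $H\times_PX$. We denote by $\Ind_\lambda\mcc$ the direct image of this complex under the action map $H\times_PX\to X$. By the decomposition theorem, $\Ind_\lambda\mcc$ is a direct sum of shifts of simple sheaves. These are said to \emph{occur} in it.

Let $Z=Z(H,X)$ be the largest central torus of $H$ acting trivially on $X$. A simple sheaf $\mcg$ is \emph{cuspidal} if $\Res_\lambda\mcg=0$ for every cocharacter $\lambda$ of $H$ not lying in $Z$.

\begin{theorem}\label{th:cusp}
Let $\mcg=\IC(O,\mcl)$ be cuspidal. Then$:$

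{\rm (i)} $\dim X=\dim H/Z$.

{\rm (ii)} $\Ext^*_{H/Z}(\mcg,\mcg)=\bc$, and $\Ext^*_H(\mcg,\mcf)=\Ext^*_H(\mcf,\mcg)=0$ for every simple sheaf $\mcf\not\cong\mcg$.

{\rm (iii)} $\mcg$ is clean, that is, its stalks vanish outside $O$. The stabilizer in $H/Z$ of a point of $O$ has unipotent identity component.
\end{theorem}

Call a cocharacter $\lambda$ of a torus $S\subset H$ \emph{generic in $S$} if no nonzero weight of $S$ on $\fg\oplus\fh$ vanishes on $\lambda$. Then $X^\lambda=X^S$, and $L$ is the centralizer of $S$. A \emph{cuspidal datum} $(S,\lambda,F,\mcc)$ consists of such a pair $(S,\lambda)$, a component $F$ of $X^S$ with $Z(L,F)=S$, and a cuspidal sheaf $\mcc$ of $(L,F)$. We write $R_H=\HH^*(BH)=\bc[\fh]^H$.

\begin{theorem}\label{th:series}
{\rm (i)} Every simple sheaf occurs in $\Ind_\lambda\mcc$ for some cuspidal datum $(S,\lambda,F,\mcc)$.

{\rm (ii)} Suppose that $\mcg$ and $\mcg'$ arise in this way from data with tori $S$ and $S'$, and that $\Ext^*_H(\mcg,\mcg')\ne0$. Then $S$ and $S'$ are conjugate, and $\Ext^*_H(\mcg,\mcg')$ is a Cohen--Macaulay $R_H$-module whose support is the image of ${\rm Lie}\,S$ in ${\rm Spec}\,R_H$.

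In particular $\mcg$ determines $S$ up to conjugacy, and $D_H(X)$ is a direct sum of subcategories indexed by these conjugacy classes.
\end{theorem}

The data in which $S$ is a maximal torus relate all the orbits to Schubert varieties.

\begin{corollary}\label{cor:even}
Let $O$ and $O'$ be $H$-orbits on $X$.

{\rm (i)} There are a Borel subgroup $B$ of $H$ and a $B$-stable Schubert variety $\Sigma\subset X$ such that $\IC(O,\bc)$ occurs in the direct image of the intersection complex under $H\times_B\Sigma\to X$.

{\rm (ii)} $\IH^n(\overline O)=0$ for odd $n$, and $\IH^{2p}(\overline O)$ is of Hodge type $(p,p)$.

{\rm (iii)} $\Ext^n_H(\IC(O,\bc),\IC(O',\bc))=0$ unless $n\equiv\dim O+\dim O'\pmod 2$.
\end{corollary}

\begin{remark}
(i) Theorems \ref{th:cusp} and \ref{th:series} are modelled on Lusztig's results for unipotent classes and graded Lie algebras (\cite{L1}, \cite{L2}) and on the orthogonal decomposition in \cite{RR}.

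(ii) A triple flag variety $\mct$ of finite type satisfies $\dim\mct\le\dim H$, and the cases of equality are singled out in \cite[Section 1]{M1}. For semisimple $H$, Theorem \ref{th:cusp} shows that only these can carry cuspidal sheaves. The smallest example is the nontrivial local system on the open ${\rm SL}_2$-orbit in $(\bp^1)^3$.

(iii) We do not classify the cuspidal sheaves, and we do not prove that the stalks of the simple sheaves are pure. The conjecture of Soergel and Lunts for arbitrary projective varieties is not settled here.

(iv) Several tools come from Donaldson--Thomas theory. Formula (\ref{eq:rel}) is a form of dimensional reduction. Lemma \ref{lem:homog} is a variant, with coefficients, of the purity theorem of \cite{DMSS}. The approximation of an affine quotient map by proper maps is an idea used in \cite{DM}; see also \cite{Ki}. Proposition \ref{prop:dual} is in the spirit of the Serre duality of \cite{GY}. Finiteness of projective dimension, as in Lemma \ref{lem:pd}, was obtained under other hypotheses in \cite{Ka}.
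\end{remark}

The sections are arranged in the following way.

Section 2 recalls the results we need on Hodge modules and shows that the moment map sends the conormal vectors of the orbits into the null cone of $H$.

In Section 3 we express $\Ext^*_H(\mcf,\mcg)$ through the vanishing cycles of a homogeneous function. By the result on the null cone, they are concentrated at one point of an affine quotient. This gives Theorems \ref{th:pure} and \ref{th:formal}.

In Section 4 the same construction gives a duality for complexes with no hyperbolic restrictions, and hence Theorem \ref{th:cusp}. In Section 5 we apply this duality to the simple $A$-modules and prove Theorem \ref{th:series} and Corollary \ref{cor:even}. Two general lemmas are placed in the appendix.

\section{Conormal vectors and the null cone}

\subsection{Preliminaries}

We use mixed Hodge modules (\cite{Sa}) and their extension to quotient stacks (\cite{T}). Equivariant local systems on orbits have finite monodromy. So we may take coefficients in a sufficiently large number field, and extend them to $\bc$ when the Hodge structure is forgotten. We adjoin formally a square root of the Tate twist.

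A \emph{mixed complex} is a bounded complex of mixed Hodge modules, equivariant when a group is present. A \emph{pure} complex is one which is pure of weight $0$. Likewise a graded mixed Hodge structure $\bigoplus E^n$ is \emph{pure} if each $E^n$ has weight $n$. Verdier duality is denoted by $\bd$. We use the following known facts.

\smallskip
(H1) Purity is preserved by $\bd$, external products, smooth inverse images and proper direct images. The complex underlying a pure complex is a direct sum of shifted simple perverse sheaves.

(H2) For mixed complexes $\mcf$ and $\mcg$, the groups $\Ext^n_H(\mcf,\mcg)$ of the underlying complexes carry mixed Hodge structures. Every morphism of Hodge structures $E\to\Ext^0_H(\mcf,\mcg)$ comes from a morphism of mixed complexes $E\otimes\mcf\to\mcg$. (The category of polarizable mixed Hodge structures has homological dimension one.)

(H3) The vanishing cycle functor $\phi_f$, normalized to be perverse exact, commutes with smooth inverse images and proper direct images. Its unipotent part commutes with $\bd$. For a pure Hodge module of weight $w$, the weight filtration of the unipotent part is the monodromy filtration centered at $w$.

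(H4) On underlying complexes $\phi_f\mck=(R\Gamma_{\{{\rm Re}f\le0\}}\mck)|_{f^{-1}(0)}$. Its support consists of points $x$ with $df_x\in\sing(\mck)$, where $\sing$ is the singular support (\cite[Chapter VIII]{KS}).

(H5) (Braden \cite{Br}.) Define $\Res_\lambda=r_*j^!$ as in Section 1, on any smooth variety with a $\bc^\times$-action. On equivariant complexes we have $r_!j^*\cong\Res_{\lambda^{-1}}$. Consequently $\bd\Res_\lambda\cong\Res_{\lambda^{-1}}\bd$, and $\Res_\lambda$ preserves purity.

\smallskip
The statements on proper direct images also hold for a proper morphism from a Deligne--Mumford stack to a variety. Indeed, the direct image to the coarse space is \'etale locally the invariant part of a finite direct image.

If $Z$ is a central torus acting trivially, then $H$ and $H/Z$ have the same simple sheaves, and for these
\begin{equation}\label{eq:center}
\Ext^*_H(\mcf,\mcg)\cong\Ext^*_{H/Z}(\mcf,\mcg)\otimes_{R_{H/Z}}R_H.
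\end{equation}

\subsection{Fixed points of a torus}

Let $\lambda$ be a cocharacter of $H$. Write $G^+=G^\lambda\ltimes U$ for the attracting parabolic subgroup of $\lambda$ in $G$. The components $F$ of $X^\lambda$ are flag varieties of $G^\lambda$. Their attracting sets $C$, which we call \emph{cells}, are the $G^+$-orbits. The fibers of $r:C\to F$ are the $U$-orbits, and they are affine spaces.

If $\nu$ is a cocharacter of $L$ and $N$ is large, the cells of $\lambda^N\nu$ are the inverse images under $r$ of the cells of $\nu$ in $X^\lambda$. So base change gives
\begin{equation}\label{eq:trans}
\Res_\nu\Res_\lambda\cong\Res_{\lambda^N\nu}.
\end{equation}

The next lemma is well known.

\begin{lemma}\label{lem:fixed}
Let $S\subset H$ be a torus with centralizer $L$. Then $L$ has finitely many orbits on $X^S$.
\end{lemma}

\begin{proof}
For an $H$-orbit $O$, the variety $O^S$ is smooth. Its tangent space at $x$ is $(\fh x)^S=\fh^Sx$. So the $L$-orbits in $O^S$ are open, and they are finite in number.
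\end{proof}

\subsection{A lemma on the conormal variety}

Let $\mu:T^*X\to\fg^*$ be the moment map of $G$. It is proper. Let $\Lambda\subset T^*X$ be the union of the conormal bundles of the $H$-orbits. Then $\Lambda$ is the inverse image under $\mu$ of the annihilator of $\fh$. It contains the singular support of every object of $D_H(X)$.

\begin{lemma}\label{lem:null}
For every $\xi\in\mu(\Lambda)$, the closure of $H\xi$ contains $0$.
\end{lemma}

\begin{proof}
The set $\mu(\Lambda)$ is closed and $H$-stable. So it suffices to show that $\xi=0$ if $H\xi$ is closed. In this case the stabilizer $H_\xi$ is reductive. Let $S$ be a maximal torus of $H_\xi$ and $L$ its centralizer in $H$. The projective variety $\mu^{-1}(\xi)\subset\Lambda$ contains an $S$-fixed point $z$.

We have $(T^*X)^S=T^*(X^S)$. So $z$ is a covector of a component $F$ of $X^S$, and it lies in the conormal bundle $N\subset T^*F$ of an $L$-orbit. The stabilizer $L_z$ contains $S$ and is contained in the centralizer of $S$ in $H_\xi$. Hence its identity component is $S$. By Lemma \ref{lem:fixed} the group $L/S$ has an open orbit on $F$. Therefore
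$$\dim Lz=\dim L/S\ge\dim F=\dim N.$$
Thus $Lz$ is the unique open orbit in $N$, and so it is stable under scalar multiplication. It follows that $\bc^\times\xi\subset H\xi$. As $H\xi$ is closed, we get $\xi=0$.
\end{proof}

\section{Purity and formality}

\subsection{A complex on $G$}\label{sec:M}

Let $\mcf$ and $\mcg$ be $H$-equivariant mixed complexes on $X$. Let $H$ act on $G$ by conjugation, and consider the equivariant maps
$$G\stackrel{a}{\longleftarrow}G\times X\stackrel{q}{\longrightarrow}X\times X,\qquad a(g,x)=g,\quad q(g,x)=(x,gx).$$
The map $a$ is proper and $q$ is smooth. Put
$$\mcm=\mcm(\mcf,\mcg)=a_*q^!(\bd\mcf\boxtimes\mcg).$$
This complex is pure if $\mcf$ and $\mcg$ are pure. The restriction of $q$ to $\{1\}\times X$ is the diagonal. Hence base change gives
\begin{equation}\label{eq:costalk}
\HH^*_H(G,G-\{1\};\mcm)\cong\Ext^*_H(\mcf,\mcg).
\end{equation}

At a point $(1,x)$, the inverse image under $q$ of a covector $(\eta,\eta')$ is $(\mu(\eta'),\eta+\eta')\in\fg^*\oplus T_x^*X$. So the estimates of singular supports for smooth inverse images and proper direct images (\cite[Section 5.4]{KS}) give
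\begin{equation}\label{eq:ss}
\sing(\mcm)\cap T_1^*G\subset\mu(\Lambda).
\end{equation}

Let $\mathfrak m\subset\bc[G]$ be the ideal of the point $1$. An $H$-equivariant splitting of $\mathfrak m\to\mathfrak m/\mathfrak m^2$ defines an equivariant map $\ell:G\to\fg$ with $\ell(1)=0$ and $d\ell_1={\rm id}$. The sets $\{1\}$ and $\ell^{-1}(0)-\{1\}$ are disjoint, closed and $H$-stable. Choose an invariant function which is $1$ on the first and $0$ on the second. Let $G'$ be the affine open set on which it does not vanish. Define
$$V=G'\times\fg^*,\qquad f(g,\xi)=\langle\xi,\ell(g)\rangle,\qquad V_1=f^{-1}(1).$$
The function $f$ is $H$-invariant. Let $\bc^\times$ act on $V$ by multiplication on $\xi$, so that $f$ has degree one.

We write $\mck=\mck(\mcf,\mcg)$ for the ordinary inverse image of $\mcm$ on $V$, and also on any variety over $V$. The projections $V\to G'$ and $V_1\to G'-\{1\}$ are bundles of affine spaces. So (\ref{eq:costalk}) yields an isomorphism of mixed Hodge structures
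\begin{equation}\label{eq:rel}
\Ext^*_H(\mcf,\mcg)\cong\HH^*_H(V,V_1;\mck).
\end{equation}

Put $Y={\rm Spec}\,\bc[V]^H$, and let $o\in Y$ be the image of $(1,0)$. We regard $f$ also as a function on $Y$ and write $Y_1=f^{-1}(1)\subset Y$.

\begin{lemma}\label{lem:supp}
The support of $\phi_f\mck$ in $V$ is mapped into $\{o\}$.
\end{lemma}

\begin{proof}
Let $(g,\xi)$ be a point of the support. By (H4), $df$ belongs to $\sing(\mck)$ at this point. The complex $\mck$ is constant along $\fg^*$, so the derivative $\ell(g)$ of $f$ with respect to $\xi$ vanishes. Thus $g=1$. The derivative with respect to $g$ is then $\xi$, and so $\xi\in\mu(\Lambda)$ by (\ref{eq:ss}). By Lemma \ref{lem:null}, the closure of the orbit of $(1,\xi)$ contains $(1,0)$.
\end{proof}

\subsection{A lemma on homogeneous functions}

The algebra $\bc[Y]$ is nonnegatively graded and $f$ has degree one. Nothing else about $Y$ is used in the next lemma.

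\begin{lemma}\label{lem:homog}
Let $\mathcal E$ be a $\bc^\times$-equivariant mixed complex on $Y$ such that $\phi_f\mathcal E$ is supported in $\{o\}$.

{\rm (i)} If $\mathcal E$ is pure, then $\HH^*(Y,Y_1;\mathcal E)$ is pure.

{\rm (ii)} $\dim\gr^W_w\HH^n(Y,Y_1;\mathcal E)=\dim\gr^W_{-w}\HH^{-n}(Y,Y_1;\bd\mathcal E)$ for all $n$ and $w$.
\end{lemma}

\begin{proof}
The complex $f_*\mathcal E$ on the line $\bc$, with coordinate $t$, is equivariant for the standard action of $\bc^\times$. We have
$$\HH^*(Y,Y_1;\mathcal E)=\HH^*(\bc,\{1\};f_*\mathcal E).$$
A simple equivariant Hodge module on $\bc$ is either constant or supported at $0$. The functors $R\Gamma(\bc,\{1\};-)$ and $\phi_t$ both annihilate the modules of the first kind, and both send a module of the second kind to its fiber. Hence both are exact on equivariant mixed Hodge modules, and
\begin{equation}\label{eq:line}
\dim\gr^W_w\HH^n(Y,Y_1;\mathcal E)=\dim\gr^W_w\HH^n(\phi_tf_*\mathcal E).
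\end{equation}
The monodromy on $\HH^n(\phi_tf_*\mathcal E)$ is trivial, because the perverse cohomology sheaves of $f_*\mathcal E$ are equivariant.

There is a natural map
\begin{equation}\label{eq:comp}
\phi_tf_*\mathcal E\longrightarrow R\Gamma(f^{-1}(0),\phi_f\mathcal E)=(\phi_f\mathcal E)_o
\end{equation}
compatible with the Hodge structures and the monodromy. It is obtained by factoring $f$ as an open immersion followed by a proper map. We claim that it is an isomorphism. Put $\mathcal E'=R\Gamma_{\{{\rm Re}f\le0\}}\mathcal E$. This complex is conic for the action of the positive real numbers. By (H4) and the contraction principle for conic sheaves (\cite[Proposition 3.7.5]{KS}), the map (\ref{eq:comp}) is the restriction
$$R\Gamma(Y,\mathcal E')\to R\Gamma(f^{-1}(0),\mathcal E').$$
The action contracts both $Y$ and $f^{-1}(0)$ onto the fixed point set $Y^{\bc^\times}$. So, by the same principle, both sides restrict isomorphically to $R\Gamma(Y^{\bc^\times},\mathcal E')$. This proves the claim.

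Thus $\HH^n(\phi_f\mathcal E)_o=\phi_f({}^p\HH^n\mathcal E)$ has trivial monodromy. By (H3) it has weight $n$ when $\mathcal E$ is pure, and in general it is dual to $\HH^{-n}(\phi_f\bd\mathcal E)_o$. Now (i) and (ii) follow from (\ref{eq:line}), applied to $\mathcal E$ and $\bd\mathcal E$.
\end{proof}

\subsection{Proof of Theorem \ref{th:pure}}\label{sec:pure}

Let $\mcb=\bp(E)\times H/B$ be a variety with a linearization as in Lemma \ref{lem:git} in the appendix. Every semistable point of $V\times\mcb$ is then stable. Let $\Omega\subset V\times\mcb$ be the set of stable points, and put $\Omega_1=\Omega\cap(V_1\times\mcb)$. The quotient stack $[\Omega/H]$ is a Deligne--Mumford stack, and
$$\rho:[\Omega/H]\to Y$$
is proper and $\bc^\times$-equivariant. By Lemma \ref{lem:supp} and (H3), the complex $\phi_f\rho_*\mck$ is supported in $\{o\}$. So Lemma \ref{lem:homog} applies to
\begin{equation}\label{eq:stable}
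\HH^*_H(\Omega,\Omega_1;\mck)=\HH^*(Y,Y_1;\rho_*\mck).
\end{equation}
Suppose now that $\mcf$ and $\mcg$ are pure. Then $\rho_*\mck$ is pure, and hence so is (\ref{eq:stable}).

The map $\HH^*_H(\mcb)\to\HH^*(\mcb)$ is surjective. So (\ref{eq:rel}) and the Leray--Hirsch theorem give
\begin{equation}\label{eq:LH}
\HH^*_H(V\times\mcb,V_1\times\mcb;\mck)\cong\Ext^*_H(\mcf,\mcg)\otimes\HH^*(\mcb).
\end{equation}
Fix $n$. By Lemma \ref{lem:git} we can arrange that $\Omega$ contains $V\times(\mcb-\mcb')$, where $\mcb'$ is a closed invariant subset of arbitrarily large codimension. The complex $\mcm$ is bounded and independent of $\mcb$. So, when the codimension is large, the left side of (\ref{eq:LH}) is unchanged in degree $n$ on replacing $\mcb$ by $\mcb-\mcb'$. It follows that the morphism of mixed Hodge structures
$$\Ext^n_H(\mcf,\mcg)\longrightarrow\HH^n_H(\Omega,\Omega_1;\mck)$$
is injective. Its target is pure of weight $n$, and the theorem follows. \hfill$\square$

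\subsection{Proof of Theorem \ref{th:formal}}

The passage from purity to formality is standard (compare \cite{CH}, \cite{Sch}). By \cite{T}, mixed Hodge modules on $[X/H]$ and their operations have an $\infty$-categorical enhancement. So $\RHom_H(\mci,\mci)$ is an algebra in the derived category of ind-objects of mixed Hodge structures. Over $\bc$, Deligne's splitting of the weight filtration is an exact tensor functor to graded vector spaces. Hence $\RHom_H(\mci,\mci)$ is represented by a dg algebra $R=\bigoplus_wR_w$ with an additional grading by weight.

By Theorem \ref{th:pure}, $\HH^n(R_w)=0$ for $n\ne w$. Therefore the dg subalgebra $\bigoplus_w\tau_{\le w}R_w$ maps quasi-isomorphically both to $R$ and to $A$. This proves formality. The category $D_H(X)$ is idempotent complete and is generated by the summands of $\mci$. So $\RHom_H(\mci,-)$ is the required equivalence. \hfill$\square$

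\section{Cuspidal sheaves}

\subsection{A duality}

Put $\delta=\dim X-\dim H$. We have $\delta\le0$, since there is an open orbit.

\begin{proposition}\label{prop:dual}
Let $\mcf$ and $\mcg$ be $H$-equivariant mixed complexes on $X$. Suppose that $\Res_\lambda\mcg=0$ for every nontrivial cocharacter $\lambda$ of $H$. Then, for all $n$ and $w$,
$$\dim\gr^W_w\Ext^n_H(\mcf,\mcg)=\dim\gr^W_{2\delta-w}\Ext^{2\delta-n}_H(\mcg,\mcf).$$
\end{proposition}

\begin{proof}
(A) We first show that $\Res_\lambda\mcm=0$ for every nontrivial $\lambda$. The attracting set in $G$ is $G^+$ and the fixed point set is $G^\lambda$. By base change, $\Res_\lambda\mcm$ is the direct image under $G^+\times X\to G^\lambda$ of the $!$-restriction of $q^!(\bd\mcf\boxtimes\mcg)$. Decompose $X$ into cells. It is enough to prove that the $!$-restriction to each $G^+\times C$ has zero direct image on $G^\lambda\times F$.

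The map $q$ sends $G^+\times C$ to $C\times C$ and $G^\lambda\times F$ to $F\times F$. The limit map factors as
$$G^+\times C\longrightarrow(G^\lambda\times F)\times_{F\times F}(C\times C)\longrightarrow G^\lambda\times F.$$
The first map is a fiber bundle whose fibers are cosets of stabilizers in $U$, and these are affine spaces. So, by base change and the K\"unneth formula, the direct image in question is a shift of the $!$-inverse image of
$$(\Res_\lambda\bd\mcf)|_F\boxtimes(\Res_\lambda\mcg)|_F=0.$$

(B) Take $\mcb$ and $\Omega$ as in Section \ref{sec:pure}. We use the Kirwan--Ness stratification (\cite{Kir}; see \cite[Section 2.1]{HL} for varieties projective over an affine variety). It decomposes the complement of $\Omega$ in $V\times\mcb$ into finitely many locally closed strata, which can be removed one at a time as closed subsets. Each stratum has the form $H\times_PN^+$. Here $P$ is the parabolic subgroup of a nontrivial cocharacter $\lambda$, and $N^+$ is the attracting set of an $L$-stable open subset $N$ of $(V\times\mcb)^\lambda$.

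The equivariant cohomology of the $!$-restriction of $\mck$ to this stratum is a shift of $\HH^*_L(N,\Res_\lambda\mck)$. On each component, $\Res_\lambda\mck$ is the external product of $\Res_\lambda\mcm$ with a shifted constant sheaf. So it vanishes by (A), and we obtain
$$\HH^*_H(V\times\mcb;\mck)\cong\HH^*_H(\Omega;\mck).$$
The function $f$ is constant on the fibers of $N^+\to N$. So the same argument applies on the open set $\{f\ne0\}\cong\bc^\times\times V_1\times\mcb$. As $\mck$ is constant along the first factor, the conclusion holds on $V_1\times\mcb$ too. Thus (\ref{eq:stable}) and (\ref{eq:LH}) give
\begin{equation}\label{eq:exact}
\Ext^*_H(\mcf,\mcg)\otimes\HH^*(\mcb)\cong\HH^*(Y,Y_1;\rho_*\mck(\mcf,\mcg)).
\end{equation}
In particular $\Ext^*_H(\mcf,\mcg)$ is finite dimensional. By (H5) the complex $\bd\mcg$ satisfies the same hypothesis as $\mcg$. So (\ref{eq:exact}) holds also for the pair $(\bd\mcf,\bd\mcg)$, and $\Ext^*_H(\bd\mcf,\bd\mcg)=\Ext^*_H(\mcg,\mcf)$.

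(C) Put $b=\dim\mcb$. The map $q$ has relative dimension $\dim G-\dim X$, and $V\times\mcb\to G'$ has relative dimension $\dim G+b$. The passage to the quotient stack lowers the dimension by $\dim H$. Hence on $[\Omega/H]$ we have
$$\bd\mck(\mcf,\mcg)\cong\mck(\bd\mcf,\bd\mcg)[2c](c),$$
where
$$c=-(\dim G-\dim X)+(\dim G+b)-\dim H=\delta+b.$$

Write
$$p_{\mcf,\mcg}(t,s)=\sum_{n,w}\dim\gr^W_w\Ext^n_H(\mcf,\mcg)\,t^ns^w,$$
and define $p_\mcb$ in the same way from $\HH^*(\mcb)$. Since $\rho_*$ commutes with $\bd$, Lemma \ref{lem:homog} (ii) and (\ref{eq:exact}) give
$$p_{\mcf,\mcg}(t^{-1},s^{-1})\,p_\mcb(t^{-1},s^{-1})=(ts)^{-2c}\,p_{\mcg,\mcf}(t,s)\,p_\mcb(t,s).$$
By Poincar\'e duality $p_\mcb(t^{-1},s^{-1})=(ts)^{-2b}p_\mcb(t,s)$. Cancelling $p_\mcb$, we get the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{th:cusp}}

By (\ref{eq:center}) we may replace $H$ by $H/Z$. A positive power of any cocharacter of $H/Z$ lifts to $H$, so Proposition \ref{prop:dual} then applies to $\mcg$.

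Perverse sheaves have no extensions of negative degree. Taking $\mcf=\mcg$ and $n=0$, we find $\delta\ge0$. Hence $\delta=0$, which is (i). For any simple sheaf $\mcf$, the proposition now shows that $\Ext^n_H(\mcf,\mcg)$ and $\Ext^n_H(\mcg,\mcf)$ vanish for $n\ne0$. This is (ii).

Let $i$ be the inclusion of $\overline O-O$. The complex $i_*i^*\mcg$ is a successive extension of shifts of simple sheaves different from $\mcg$. So (ii) gives
$$\Hom(i^*\mcg,i^*\mcg)=\Hom(\mcg,i_*i^*\mcg)=0,$$
and $\mcg$ is clean. It follows that $\Ext^*_H(\mcg,\mcg)=\HH^*_H(O,\mathcal End\,\mcl)$. This contains $\HH^*(BH_x)$ for $x\in O$. By (ii) the group $H_x$ contains no nontrivial torus, which completes the proof of (iii). \hfill$\square$

\section{Induction from cuspidal data}

\subsection{Extensions from an induced complex}

Let $\mcc$ be a simple sheaf on a component $F$ of $X^\lambda$, and let $\mcn\in D_H(X)$. The map $H\times_PX\to X$ is smooth and proper. So adjunction gives an isomorphism of $R_H$-modules
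\begin{equation}\label{eq:adj}
\Ext^*_H(\Ind_\lambda\mcc,\mcn)\cong\Ext_L^{*+2\dim H/P}(\widetilde\mcc,\mcn).
\end{equation}
The sheaf $\widetilde\mcc$ is $U$-equivariant. So its restriction to a cell $C'$ is $r^*(\widetilde\mcc|_{F'})$, where $F'=r(C')$. Filter $X$ by closed unions of cells. Then (\ref{eq:adj}) is built, through long exact sequences, from the groups
\begin{equation}\label{eq:pieces}
\Ext^*_L(\widetilde\mcc|_{F'},(\Res_\lambda\mcn)|_{F'}),\qquad C'\subset\overline C.
\end{equation}

\begin{lemma}\label{lem:detect}
{\rm (i)} If $\Res_\lambda\mcn=0$, then $\Ext^*_H(\Ind_\lambda\mcc,\mcn)=0$ for all $\mcc$.

{\rm (ii)} If $\Res_\lambda\mcn\ne0$, then some simple sheaf $\mcc$ on some component $F$ satisfies
$$\Ext^*_L(\mcc,(\Res_\lambda\mcn)|_F)\ne0\quad\mbox{and}\quad\Ext^*_H(\Ind_\lambda\mcc,\mcn)\ne0.$$
\end{lemma}

\begin{proof}
Part (i) is clear from (\ref{eq:pieces}). For (ii), among the components on which $\Res_\lambda\mcn$ is nonzero, choose $F$ with $\dim C$ minimal. The simple sheaves generate $D_L(F)$, so the first group is nonzero for some $\mcc$. Up to a shift, it is the only nonzero group in (\ref{eq:pieces}). Hence the second group is nonzero too.
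\end{proof}

\subsection{Simple modules over $A$}

The algebra $A$ is nonnegatively graded, and $A^0$ is a product of copies of $\bc$ indexed by the simple sheaves. It is a finite module over $R_H$, as is the equivariant cohomology of any bounded constructible complex. So $A$ is noetherian. Put
$$\mathbb E(\mcn)=\Ext^*_H(\mci,\mcn).$$
For a simple sheaf $\mcg$, the right $A$-module $\mathbb E(\mcg)$ is projective. Let $M_\mcg=\mathbb E(\mcg)/\mathbb E^{>0}(\mcg)$ be its one-dimensional quotient.

\begin{lemma}\label{lem:pd}
The graded module $M_\mcg$ has finite projective dimension.
\end{lemma}

\begin{proof}
We show that $M_\mcg$ is a perfect dg module, by descending induction on the dimension of the orbit $O$ of $\mcg$. Let $x\in O$ and let $e:H\to X$ be the orbit map of $x$. Under Theorem \ref{th:formal}, the complex $e_*\bc$ corresponds to a perfect dg module $N$. For a simple sheaf $\mcf$, the space $\Ext^*_H(\mcf,e_*\bc)$ is dual to the stalk $\mcf_x$.

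So $\HH^*(N)$ is finite dimensional, and its composition factors $M_\mcf$ are of two kinds. In the first, the support of $\mcf$ strictly contains $\overline O$. These factors are perfect by induction. In the second, the support is $\overline O$. These factors all lie in one degree, and $M_\mcg$ is among them. By Lemma \ref{lem:dg} in the appendix, $N$ is isomorphic to a shift of their direct sum in the quotient of the derived category by the perfect modules. Hence this direct sum is perfect, and so is its summand $M_\mcg$.

It follows that $M_\mcg\otimes^{\mathbb L}_AA^0$ has finite dimensional cohomology. This cohomology is $\bigoplus_k{\rm Tor}^A_k(M_\mcg,A^0)$ with its total grading. So the minimal graded projective resolution of $M_\mcg$ is finite.
\end{proof}

\begin{lemma}\label{lem:N}
For each simple sheaf $\mcg$ there is a mixed complex $\mcn_\mcg$ with the following properties.

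{\rm (i)} $\mathbb E(\mcn_\mcg)\cong M_\mcg$, in degree $0$ and of weight $0$.

{\rm (ii)} If $\Ext^*_H(\mcn_\mcg,\mci)$ is pure, then $\mcn_\mcg=\mcg$.
\end{lemma}

\begin{proof}
Let $d$ be the projective dimension of $M_\mcg$, and let $J_k$ be its $k$-th syzygy in the minimal graded resolution. Then $J_k$ lies in degrees $\ge k$, and $J_{d+1}=0$. Put $\mcn_0=\mcp_0=\mcg$. For $1\le k\le d$ we construct pure complexes $\mcp_k$ and distinguished triangles of mixed complexes
\begin{equation}\label{eq:tower}
\mcp_k[k-1]\longrightarrow\mcn_{k-1}\longrightarrow\mcn_k\longrightarrow\mcp_k[k].
\end{equation}
We require that $\mathbb E(\mcp_k)$ is the projective cover of $J_k$, that the part of $\mathbb E(\mcn_k)$ of degree $\le0$ is $M_\mcg$, and that the last arrow identifies $\mathbb E^{>0}(\mcn_k)$ with $J_{k+1}[k]\subset\mathbb E(\mcp_k)[k]$.

Suppose that this has been done for $k-1$. Then $J_k$ is a Hodge substructure of $\mathbb E(\mcp_{k-1})$, so it is pure by Theorem \ref{th:pure}. Polarizable Hodge structures are semisimple. So we can choose a complement of $J_kA^{>0}$ in $J_k$ which is a sum of Hodge substructures $E_{\mcf,n}$, where $E_{\mcf,n}$ has degree $n$ and belongs to the idempotent of the simple sheaf $\mcf$. Put
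$$\mcp_k=\bigoplus_{\mcf,n}E_{\mcf,n}\otimes\mcf[-n].$$
By (H2) the inclusions of the $E_{\mcf,n}$ come from a morphism $\mcp_k[k-1]\to\mcn_{k-1}$. It induces the projective cover of $J_k$. Let $\mcn_k$ be its cone. We get an exact sequence
$$0\to M_\mcg\to\mathbb E(\mcn_k)\to J_{k+1}[k]\to0.$$
The last module lies in degrees $\ge1$, so our requirements hold for $k$. The complex $\mcn_\mcg=\mcn_d$ satisfies (i).

For (ii), suppose that $d>0$ and that $\Ext^*_H(\mcn_d,\mci)$ is pure. By Theorem \ref{th:pure}, the group $\Ext^n_H(\mcp_k[k],\mci)$ has weight $n-k$. Hence $\Ext^n_H(\mcn_k,\mci)$ has weights $\ge n-k$, and its part of weight $n-k$ is the image of $\Ext^n_H(\mcp_k[k],\mci)$. Consider the exact sequence
$$\Ext^{n-1}_H(\mcn_{d-1},\mci)\to\Ext^n_H(\mcp_d[d],\mci)\to\Ext^n_H(\mcn_d,\mci).$$
The second map goes from weight $n-d$ to weight $n$, so it is zero. Thus the first map is surjective, even on the part of weight $n-d$. Consequently
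$$\Ext^*_H(\mcp_{d-1},\mci)\to\Ext^*_H(\mcp_d,\mci)$$
is surjective. This means that the last differential $\mathbb E(\mcp_d)\to\mathbb E(\mcp_{d-1})$ of the resolution is a split injection, which contradicts minimality. So $d=0$.
\end{proof}

\subsection{Sheaves which are not induced}

\begin{proposition}\label{prop:notind}
Suppose that a simple sheaf $\mcg$ does not occur in any $\Ind_\lambda\mcc$ with $\lambda$ not lying in $Z(H,X)$. Then $\mcg$ is cuspidal.
\end{proposition}

\begin{proof}
As before, we may replace $H$ by $H/Z$. Let $\lambda$ be nontrivial. By the hypothesis and Lemma \ref{lem:N} (i), we have $\Ext^*_H(\Ind_\lambda\mcc,\mcn_\mcg)=0$ for all $\mcc$. So $\Res_\lambda\mcn_\mcg=0$ by Lemma \ref{lem:detect} (ii).

We can therefore apply Proposition \ref{prop:dual} to the pair $(\mci,\mcn_\mcg)$. It shows that $\Ext^*_H(\mcn_\mcg,\mci)$ is concentrated in degree $2\delta$ and has weight $2\delta$. By Lemma \ref{lem:N} (ii) we have $\mcn_\mcg=\mcg$. Hence $\Res_\lambda\mcg=0$ for every nontrivial $\lambda$.
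\end{proof}

\subsection{Proof of Theorem \ref{th:series} (i)}

Put $\mcn=\mcn_\mcg$. Consider the pairs $(S,\lambda)$ such that $\lambda$ is generic in $S$ and $\Res_\lambda\mcn\ne0$. The trivial torus gives one such pair. Choose one with $\dim S$ maximal.

Let $\nu$ be a cocharacter of $L$ not lying in $S$. For large $N$, the cocharacter $\lambda^N\nu$ is generic in the larger torus $S\cdot\nu(\bc^\times)$. So (\ref{eq:trans}) gives
\begin{equation}\label{eq:max}
\Res_\nu\Res_\lambda\mcn=0.
\end{equation}
Take $F$ and $\mcc$ as in Lemma \ref{lem:detect} (ii). If $\nu$ lies in $Z(L,F)$, then $\Res_\nu$ is the identity on $F$. Hence (\ref{eq:max}) forces $Z(L,F)=S$.

Now apply Lemma \ref{lem:detect} (i) to $(L,F)$ and the complex $(\Res_\lambda\mcn)|_F$. By (\ref{eq:max}) and the choice of $\mcc$, the sheaf $\mcc$ does not occur in any complex induced along a cocharacter of $L$ not lying in $S$. By Proposition \ref{prop:notind}, $\mcc$ is cuspidal. So $(S,\lambda,F,\mcc)$ is a cuspidal datum. Finally $\Ext^*_H(\Ind_\lambda\mcc,\mcn)\ne0$, and by Lemma \ref{lem:N} (i) this says that $\mcg$ occurs in $\Ind_\lambda\mcc$. \hfill$\square$

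\subsection{Proof of Theorem \ref{th:series} (ii)}

Fix a cuspidal datum $(S,\lambda,F,\mcc)$ such that $\mcg$ occurs in $\Ind_\lambda\mcc$.

\begin{lemma}\label{lem:boundary}
For each component $F'$ of $X^S$, the complex $\widetilde\mcc|_{F'}$ is pure. If it is nonzero, then $Z(L,F')=S$ and all its simple summands are cuspidal.
\end{lemma}

\begin{proof}
The sheaf $\widetilde\mcc$ is constant along the fibers of $r$. So $\widetilde\mcc|_{F'}=(r_!j^*\widetilde\mcc)[2k](k)$ with $k=\dim C'-\dim F'$. This is pure by (H5).

Let $\mathfrak a$ be the kernel of the restriction map $R_L\to R_S$. By Theorem \ref{th:cusp} and (\ref{eq:center}), we have $\Ext^*_L(\mcc,\mcc)=R_S$. So $\mathfrak a$ acts by zero on $\mcc$.

Let $\Gamma\subset F\times X$ be the closure of the graph of $r:C\to F$. The projection $\Gamma\to F$ is a $G^\lambda$-equivariant fiber bundle, and $\Gamma\to\overline C$ is an isomorphism over $C$. By the decomposition theorem, a shift of $\widetilde\mcc$ is a direct summand of
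$${\rm pr}_{2*}({\rm pr}_1^*\mcc\otimes\IC_\Gamma).$$
This expression is an $R_L$-linear functor of $\mcc$. Hence $\mathfrak a$ acts by zero on $\widetilde\mcc$, and therefore on $\Res_\nu(\widetilde\mcc|_{F'})$ for every cocharacter $\nu$ of $L$.

The last complex is pure, and $\bc^\times$ acts trivially through $\nu$ on the variety which carries it. By (H1), the generator $u$ of $R_{\bc^\times}=\bc[u]$ acts nilpotently on this complex only if the complex is zero. Suppose that $\nu$ does not lie in the central torus $S$. Then some homogeneous element of $\mathfrak a$ restricts along $\nu$ to a nonzero multiple of a power of $u$. So $\Res_\nu(\widetilde\mcc|_{F'})=0$. This proves the remaining assertions.
\end{proof}

Take $\mcn=\mcg'$ in (\ref{eq:pieces}). Both arguments of each group are pure, by the lemma and (H5). By Theorem \ref{th:pure} for $(L,F')$, the groups are pure. So all connecting maps vanish, and the groups (\ref{eq:pieces}) are the quotients of a filtration of (\ref{eq:adj}). By Lemma \ref{lem:boundary}, Theorem \ref{th:cusp} (ii) and (\ref{eq:center}), each of them is a finite direct sum of shifts of $R_S$.

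The ring $R_S$ is finite over $R_H$. Hence $\Ext^*_H(\Ind_\lambda\mcc,\mcg')$ is a Cohen--Macaulay $R_H$-module of dimension $\dim S$, supported on the image of ${\rm Lie}\,S$. This image is irreducible of dimension $\dim S$. So the nonzero direct summand $\Ext^*_H(\mcg,\mcg')$ is Cohen--Macaulay, and its support is the whole image.

On the other hand $\Ext^*_H(\mcg,\mcg')\cong\Ext^*_H(\bd\mcg',\bd\mcg)$. Duality preserves cuspidality by (H5), and it commutes with induction up to a shift. So $\bd\mcg'$ arises from a datum with torus $S'$, and the support is also the image of ${\rm Lie}\,S'$. By Chevalley's restriction theorem, $S$ and $S'$ are conjugate. \hfill$\square$

\subsection{Proof of Corollary \ref{cor:even}}

Put $\mcg=\IC(O,\bc)$. Since $X$ is projective, $\HH^*(X,\mcg)$ is pure, and the spectral sequence for equivariant cohomology degenerates. So $\Ext^*_H(\bc_X,\mcg)$ is a free $R_H$-module. It is nonzero because $\IH^0(\overline O)=\bc$. By Theorem \ref{th:series}, $\mcg$ arises from a datum $(S,\lambda,F,\mcc)$ in which $S$ is a maximal torus. Then $P$ is a Borel subgroup $B$ of $H$, the set $X^S$ is finite by Lemma \ref{lem:fixed}, and $\widetilde\mcc$ is the intersection complex of the Schubert variety $\Sigma=\overline C$. This is (i).

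For the rest, normalize intersection complexes so that they are the constant sheaf in degree $0$ on the smooth locus. The stalks and the global cohomology of the intersection complex of $\Sigma$ lie in even degrees and are of Tate type (\cite{KL}). By the Leray spectral sequence over $H/B$, the same holds for $\IH^*(H\times_B\Sigma)$. By (i), this space has a direct summand $E\otimes\IH^*(\overline O)[-k]$, where $E$ is a nonzero Hodge structure. Since $\IH^0(\overline O)=\bc$, the integer $k$ is even and $E$ is of Tate type. This gives (ii).

Let $\mcg'$ be the intersection complex of $\overline{O'}$. By (H5), the filtration of $X$ by cells gives a filtration of $\IH^*(\overline{O'})$ whose quotients are the stalks of $\Res_\lambda\mcg'$. By (ii) these stalks lie in even degrees. So the groups (\ref{eq:pieces}) for $\mcn=\mcg'$ lie in even degrees. As $k$ is even, so does $\Ext^*_H(\mcg,\mcg')$. Restoring the perverse shifts, we obtain (iii). \hfill$\square$

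\section{Appendix}

\subsection{A linearization without strictly semistable points}

\begin{lemma}\label{lem:git}
Let a connected reductive group $H$, with Borel subgroup $B$, act on an affine variety $V$. Let $N$ be a positive integer. There are a representation $E$ of $H$ and an ample linearized line bundle on $\mcb=\bp(E)\times H/B$ whose inverse image on $V\times\mcb$ has the following properties.

{\rm (i)} Every semistable point is stable. In particular it has a finite stabilizer.

{\rm (ii)} All points of $V\times(\mcb-\mcb')$ are semistable, for some closed $H$-stable subset $\mcb'\subset\mcb$ of codimension greater than $N$.
\end{lemma}

\begin{proof}
Embed $H$ in ${\rm SL}_m$ and put $E=\Hom(\bc^{m+N},\bc^m)$. The surjective maps are stable points of $\bp(E)$ for ${\rm SL}_m$, and hence for $H$. The other points form a closed set of codimension $N+1$. Let $\mcb'$ be its inverse image in $\mcb$.

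Let $T\subset B$ be a maximal torus. Only finitely many nontrivial tori $S_1,\ldots,S_l$ occur as identity components of stabilizers in $T$ of points of $V\times\bp(E)$. Choose a character $\chi$ of $T$ which is nontrivial on each $S_i$ and defines an ample line bundle $\mcl_\chi$ on $H/B$. We take the bundle $\mathcal O(k)\boxtimes\mcl_\chi$ with $k$ large.

The points of $\mcb-\mcb'$ are then stable in $\mcb$, by \cite[Proposition 2.18]{MFK}. Pulling back invariant sections, we get (ii).

Suppose that (i) fails. Then some orbit which is closed in the semistable set has a reductive stabilizer of positive dimension. Choose a point of this orbit over the base point of $H/B$. Its stabilizer lies in $B$, so after a translation by $B$ its identity component is one of the $S_i$. This torus acts trivially on the fiber of the line bundle, because the point is semistable. But it acts by a character $(k\omega\pm\chi)|_{S_i}$, where $\omega$ is one of the finitely many weights of $E^*$. For large $k$ all these characters are nontrivial, a contradiction.
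\end{proof}

\subsection{A lemma on dg modules}

\begin{lemma}\label{lem:dg}
Let $A$ be a nonnegatively graded algebra with zero differential such that $A^0$ is a finite product of copies of $\bc$. Let $N$ be a dg module with finite dimensional cohomology. In the derived category, $N$ is a successive extension of the modules $\HH^n(N)[-n]$, on which $A$ acts through $A^0$.
\end{lemma}

\begin{proof}
By homotopy transfer over $A^0$, the module $N$ is quasi-isomorphic to $\HH^*(N)$ with a strictly unital $A_\infty$-module structure in which $m_1=0$. For homogeneous $x\in\HH^*(N)$ and $a_1,\ldots,a_{k-1}\in A^{>0}$, the element $m_k(x,a_1,\ldots,a_{k-1})$ has degree at least
$$\deg x+(k-1)+(2-k)=\deg x+1.$$
So the subspaces $\HH^{\ge n}(N)$ are submodules, and they have the stated quotients.
\end{proof}

\end{document}
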